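\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{problem}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\providecommand{\defn}[1]{\emph{#1}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Elliptic harmonic measure of quasispheres with small distortion}
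\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quasisymmetric maps, elliptic harmonic measure, absolute
  continuity, quasispheres, convex integration}

\subjclass[2020]{Primary: 30C65; Secondary: 30L10, 28A78}


\begin{abstract}
  Let $f$ be a quasisymmetric map from $S^m$ or $\R^m$, $m\geq 2$, onto
  a metric space. It is shown that $f^{-1}$ is absolutely continuous
  with respect to Hausdorff $m$-measure if the distortion of $f$ is
  close to $1$. Thus the elliptic harmonic measure has dimension at
  least $m$. The dimension is strictly larger if no weak tangent of the
  target is bi-Lipschitz to $\R^m$. In particular Gehring's problem on
  inverse absolute continuity, whose answer is negative in general, has
  a positive answer for small dilatation. For almost affine embeddings
  of the plane the exact threshold for the distortion is found to be
  $2$. Below $2$, the growth of the derivative is governed by the bending
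  of the surface. Above $2$, there are quasiconformal maps of $\R^3$
  that send almost all of a plane into a set of dimension less than $2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $f\colon X\to Y$ be a homeomorphism between metric spaces, in which
distances are written as $\abs{x-y}$. One calls $f$
\defn{quasisymmetric} if, for some homeomorphism $\Theta$ of
$[0,\infty)$, the inequality $\abs{x-y}\leq s\abs{x-z}$ implies
$\abs{f(x)-f(y)}\leq\Theta(s)\abs{f(x)-f(z)}$; see \cite{Hei}. The
\defn{distortion} of $f$ (at small scales) is
\begin{equation*}
  H(f):=\lim_{r\to0}\,\sup\left\{\frac{\abs{f(x)-f(y)}}{\abs{f(x)-f(z)}}
    : 0<\abs{x-y}\leq\abs{x-z}\leq r\right\}.
\end{equation*}

Let $m\geq2$, and let $f$ be a quasisymmetric map from $S^m$ or $\R^m$
onto a metric space $\SC$. In the first case $\SC$ is called a
\defn{quasisphere}. The image $\mu=f_*\lambda$ of Lebesgue measure is
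the \defn{elliptic harmonic measure} of $\SC$. Its null sets do not
depend on the choice of $f$. Its upper and lower dimensions are
\begin{equation*}
  \dim\mu:=\inf\{\dim_H Z:\mu(\SC\setminus Z)=0\},\qquad
  \dim_*\mu:=\inf\{\dim_H Z:\mu(Z)>0\}.
\end{equation*}

Meyer \cite{Mey} studied $\mu$ for self similar fractal surfaces
(snowspheres) and proved that $\dim\mu<\dim_H\SC$ for them. He asked
whether always $\dim\mu>2$, whether $\dim\mu$ can be seen in the
geometry of a quasisphere, and how $\mu$ is related to harmonic and
$3$-harmonic measure (Open Problems 1, 3, and 4 there).

Behind the first question stands an older one. \emph{Can $f$ send a set
of positive measure to a null set of the Hausdorff measure $\HC^m$?} For
the restriction of a quasiconformal map to a hyperplane this problem is
attributed to Gehring; see \cite{Vai} and the account in \cite{NR}. For
metric targets it was raised by Heinonen and Semmes \cite{HS}. Such
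compression is possible. This was shown by Romney \cite{Rom} for metric
targets, and by Ntalampekos and Romney \cite{NR} for quasiconformal maps
of $\R^3$. Work in the positive direction, such as \cite{BGRT},
\cite{ABT}, and \cite{Azz}, uses square Dini or Carleson conditions and
produces rectifiable pieces of the image. It does not apply to fractal
surfaces.

Our main result says that compression needs a definite amount of
distortion. Nothing is assumed about the target.

\begin{theorem}
  \label{thm:main}
  For every $m\geq2$ there is $H_0>1$ with the following property. Let
  $f$ be a quasisymmetric map from $S^m$ or $\R^m$ onto a metric space
  $\SC$, with $H(f)<H_0$. Then for almost every $x$ the quotient
  \begin{equation*}
    \frac{\abs{f(x)-f(y)}}{\abs{x-y}}
  \end{equation*}
  either stays between two positive constants, or tends to infinity, as
  $y\to x$.
\end{theorem}

Let $\mu_r$ and $\mu_s$ be the parts of $\mu$ that come from the first
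and the second alternative. A \defn{weak tangent} of $\SC$ is a pointed
Gromov--Hausdorff limit of rescaled copies of $\SC$.

\begin{theorem}
  \label{thm:measure}
  In the setting of Theorem \ref{thm:main},
  \begin{equation*}
    \mu\ll\HC^m,\quad\text{and hence}\quad\dim_*\mu\geq m.
  \end{equation*}
  The measure $\mu_r$ is carried by countably many bi-Lipschitz images
  of subsets of $\R^m$, while $\mu_s$ vanishes on every set of
  $\sigma$-finite $\HC^m$-measure. If no weak tangent of $\SC$ is
  bi-Lipschitz equivalent to $\R^m$, then $\dim_*\mu>m$.
\end{theorem}

The restriction $m\geq2$ is necessary, since there are singular
quasisymmetric maps of the line with $H(f)=1$ \cite{Car}. Fractal
examples with small distortion are the snowflaked spheres
$(S^m,\abs{x-y}^\alpha)$ and the surfaces of David and Toro \cite{DT}.

Gehring's problem thus has a positive answer for small dilatation.

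\begin{cor}
  \label{cor:gehring}
  For every $n\geq3$ there is $K_0>1$ such that the following holds for
  each $K_0$-quasiconformal map $F\colon\R^n\to\R^n$.
  \begin{enumerate}
  \item If $Z$ is a subset of a plane or round sphere of dimension
    $m\geq2$, and $\HC^m(Z)>0$, then $\HC^m(F(Z))>0$.
  \item The part $\mu_s$ of the elliptic harmonic measure of
    $F(S^{n-1})$ is singular to the $n$-harmonic measure of the image
    of the unit ball.
  \end{enumerate}
\end{cor}

How much distortion is needed to compress? We find the exact answer for
planar maps that are close to affine at all small scales; compare
\cite{ABT}. For an injective linear map $A\colon\R^2\to\R^n$ with
singular values $\sigma_1\geq\sigma_2$ put
\begin{equation*}
  \kappa(A):=\sigma_1/\sigma_2,\qquad J(A):=\sigma_1\sigma_2.
\end{equation*}
A map $f\colon\R^2\to\R^n$ is \defn{$(\epsilon,K)$-affine} if for all $x$
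and all $r$ below some $r_0>0$ there is such an $A$ with
$\kappa(A)\leq K$ and
\begin{equation}
  \label{eq:affine}
  \abs{f(y)-f(x)-A(y-x)}\leq\epsilon r\abs{A}
  \quad\text{for }\abs{y-x}\leq r.
\end{equation}
Let $P_tf$ be the heat extension of $f$. For small $\epsilon$ and
$t\leq t_0$ it parametrizes a smooth surface. Its scale invariant
\defn{bending} is $b:=t\abs{(D^2P_tf)^\perp}^2/J(DP_tf)$, where $\perp$
denotes the component normal to this surface. The total bending near $x$
down to the scale $r$ is
\begin{equation*}
  \BC(x,r):=\int_{r^2}^{t_0}\int b(x-\sqrt t\,z,t)\,\varphi(z)\,dz\,
  \frac{dt}{t}.
\end{equation*}
Here $\varphi$ is the probability density fixed in Section
\ref{sec:sums}.

\begin{theorem}
  \label{thm:affine}
  Let $f\colon\R^2\to\R^n$ be an $(\epsilon,K)$-affine embedding, where
  $1\leq K\leq2$ and $\epsilon\leq\epsilon_0(n)$. Then for almost every
  $x$ and all $y$ close to $x$,
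  \begin{equation*}
    c_1\BC(x,\abs{x-y})-C_x\leq
    2\log\frac{\abs{f(x)-f(y)}}{\abs{x-y}}
    \leq c_2\BC(x,\abs{x-y})+C_x,
  \end{equation*}
  where $c_1=K(2-K)-C\sqrt\epsilon$, $c_2=1+C(K-1+\sqrt\epsilon)$, and
  $C=C(n)$. In particular, if $K<2$ and $\epsilon$ is small in terms of
  $K$ and $n$, then $\mu\ll\HC^2$.
\end{theorem}

Suppose for example that $K$ is close to $1$, $\epsilon$ is small, and
$\BC(x,r)/\log r^{-2}\to\bar b$ almost everywhere. Then the local
H\"older exponent of $f$ is $1-(1+o(1))\bar b$, and
$\dim\mu=2/(1-(1+o(1))\bar b)$. So in this regime the dimension is seen
in the mean bending.

The number $2$ is sharp.

\begin{theorem}
  \label{thm:example}
  Let $K>2$ and $\epsilon>0$. There is a quasiconformal map
  $F\colon\R^3\to\R^3$ with the following properties.
  \begin{enumerate}
  \item $\abs{F(x)-F(y)}\leq K\abs{F(x)-F(z)}$ whenever
    $\abs{x-y}\leq\abs{x-z}$.
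  \item The restriction of $F$ to $\R^2$ is $(\epsilon,K)$-affine.
  \item There is a set $Z\subset\R^2$ of full measure with
    $\dim_HF(Z)<2$.
  \end{enumerate}
\end{theorem}

Our proof of Theorem \ref{thm:main} gives a constant $H_0$ very close to
$1$, and we know the exact threshold only in the almost affine class.
Meyer's questions are treated here for quasispheres of small distortion.
No claim is made about the cubical snowspheres of \cite{Mey}.

\medskip
The paper is organized as follows. As in Makarov's work on harmonic
measure \cite{Mak}, we regard the logarithm of the derivative as a
random walk indexed by the scale. Section \ref{sec:sums} provides the
law of large numbers that is needed.

In Section \ref{sec:norm} a norm is attached to each point and scale.
The logarithm of its mean has two drift terms. There is a gain, because
straight segments need not be shortest, and a loss, because the
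logarithm is concave. Section \ref{sec:gain} shows that the gain is
larger. To this end a flow is diverted towards the places where the
metric is small, which is impossible when $m=1$. A related idea is used
by Ding and Goswami \cite{DG} in Liouville first passage percolation.
Theorems \ref{thm:main} and \ref{thm:measure} and Corollary
\ref{cor:gehring} are proved in Section \ref{sec:proofs}.

Theorems \ref{thm:affine} and \ref{thm:example} are proved in Sections
\ref{sec:affine} and \ref{sec:example}. Both rest on the function
$\kappa+2\log\sigma_2$. For $2\times2$ matrices it is known from the
calculus of variations \cite{VMGN}, \cite{AFGKK}. The threshold appears
because this function increases with $\sigma_2$ exactly when $\kappa<2$.
We end with some open problems.

\subsection{Notation}

We write $a\asymp b$ if $a/C\leq b\leq Ca$. A constant $C_x$ may depend
on the map and on the point $x$, but not on the scale. Matrices carry
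the Hilbert--Schmidt norm and inner product $A:B$.

The heat semigroup is $P_t=e^{t\Delta}$, its kernel is $p_t$, and
$\Box:=\Delta-\partial_t$. For a function $a(x,t)$ we write
$a_t=a(\cdot,t)$. For a kernel $k$ on $\R^m$ we write
$k_{(t)}(x)=t^{-m/2}k(x/\sqrt t)$. The symbols $\nabla$, $D$, and $\dv$
refer to the space variable. Normalized measure on the unit sphere of
$\R^m$ is denoted by $dv$.

\section{Summing over scales}
\label{sec:sums}

Let $\varphi(x)=c_m(1+\abs x^2)^{-m-2}$, normalized to have integral
$1$. Each derivative of $\varphi$ is bounded by a multiple of $\varphi$.
Fix $R\geq1$. For a bounded function $a$ on $\R^m\times(0,R]$ put
\begin{equation*}
  \av a=\av a(x,\tau):=\int_\tau^1(\varphi_{(t)}*a_t)(x)\,\frac{dt}t.
\end{equation*}
We show that at almost every $x$ this behaves, as $\tau\to0$, like an
invariant integral. The following lemma is a simple relative of the
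square function estimates in \cite{CWW}.

\begin{lemma}
  \label{lem:lln}
  Let $a$ be bounded. Let $k$ be smooth with
  $\int\abs{\nabla^jk}^2/\varphi<\infty$ for $j=0,1,2$. Then for almost
  every $x$ and all $\tau\in(0,1]$,
  \begin{equation*}
    \left|\int_\tau^1((\partial_ik)_{(t)}*a_t)(x)\,\frac{dt}t\right|
    \leq C_x\bigl(1+\av{a^2}^{2/3}\bigr).
  \end{equation*}
\end{lemma}

\begin{proof}
  Put $Y=k_{(t)}*a_t$, $E=\varphi_{(t)}*a_t^2$,
  $Q(x,t)=\int_t^1E\,ds/s$, and $w=(1+Q)^{-2/3}$. The integrand in the
  statement is $\sqrt t\,\partial_iY$. By Cauchy--Schwarz,
  $t^j\abs{\nabla^jY}^2\leq CE$ for $j\leq2$. Also
  $\int_0^1Ew^2\,dt/t\leq3$. Since
  $t^{j/2}\abs{\nabla^jE}\leq CE\leq C$, and $Q$ decreases in $t$,
  \begin{equation*}
    \sqrt t\abs{\nabla w}+t\abs{\nabla^2w}
    \leq Cw\int_t^1\Bigl(\frac ts\Bigr)^{1/2}
    \frac{E(x,s)}{1+Q(x,s)}\,\frac{ds}s\leq Cw.
  \end{equation*}
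  As $w(x,t)\leq w(x,s)$ for $t\leq s$, the middle expression also gives
  \begin{equation}
    \label{eq:gradw}
    \int_0^1\sqrt t\abs{\nabla w}\,\frac{dt}t
    \leq C\int_0^1E(1+Q)^{-5/3}\,\frac{ds}s\leq C.
  \end{equation}

  Let $\chi$ be a smooth cutoff function on $\R^m$, and let
  $U=\sqrt t\,\partial_i(\chi wY)$. This function is bounded. By the
  above,
  \begin{equation*}
    \abs{\widehat U_t(\xi)}\leq
    \min\bigl(\sqrt t\abs\xi,(\sqrt t\abs\xi)^{-1}\bigr)\gamma_t(\xi),
    \quad\text{where }\int_0^1\|\gamma_t\|_2^2\,\frac{dt}t<\infty.
  \end{equation*}
  Hence $I_\tau:=\int_\tau^1U_t\,dt/t$ converges in $L^2$ to some $I$,
  and
  \begin{equation*}
    \|I_\tau-P_\tau I\|_2\leq C\int_0^1
    \min(t/\tau,\tau/t)^{1/2}\|\gamma_t\|_2\,\frac{dt}t.
  \end{equation*}
  The right side is square summable over $\tau=2^{-j}$. Since
  $P_\tau I\to I$ almost everywhere and $U$ is bounded, we obtain
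  $\sup_\tau\abs{I_\tau(x)}<\infty$ for almost every $x$. By
  \eqref{eq:gradw}, the integrals
  $\int_\tau^1w\sqrt t\,\partial_iY\,dt/t$ are then bounded for almost
  every $x$. Now integrate by parts in $t$ against the monotone function
  $1/w$.
\end{proof}

In each application we fix a bounded function $E\geq0$, the
\defn{activity}, and put $\AC=\av E$. We write $\simeq$ and $\preceq$ for
equalities and inequalities that hold for almost every $x$ and all
$\tau$, up to an error of at most $C_x(1+\AC^{2/3})$. A bounded function
$a$ is \defn{controlled} if $\av{a^2}\leq C_x(1+\AC)$ for almost every
$x$. The product of a controlled and a bounded function is controlled.

\begin{lemma}
  \label{lem:rules}
  The following rules hold.
  \begin{enumerate}
  \item \label{rule:div}
    If the vector field $X$ is controlled, then
    $\av{\sqrt t\dv X}\simeq0$.
  \item \label{rule:move}
    Let $\nu$ be a finite positive measure on $\R^m\times[1/R,R]$ with
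    finite moments of all orders. Let $a$ be controlled, and
    $a^\nu(x,t):=\int a(x+\sqrt t\,z,\rho t)\,d\nu(z,\rho)$ for
    $t\leq1$. Then $a^\nu$ is controlled and
    $\av{a^\nu}\simeq\|\nu\|\av a$.
  \item \label{rule:ftc}
    If $t\partial_tu$ and $t\Delta u$ are bounded and $\sqrt t\nabla u$
    is controlled, then $u(x,\tau)\simeq\av{t\Box u}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (\ref{rule:div}) is Lemma \ref{lem:lln} with $k=\varphi$.

  (\ref{rule:move}) Substituting $t/\rho$ for $t$ shows that, up to a
  bounded error, $\av{a^\nu}$ is obtained from $\av a$ on replacing
  $\varphi$ by $\int\varphi^{z,\rho}\,d\nu$. Here
  $\varphi^{z,\rho}(x)=\rho^{m/2}\varphi(\sqrt\rho\,x+z)$. Move
  $(z,\rho)$ to $(0,1)$ along a segment. This exhibits
  $\varphi^{z,\rho}-\varphi$ as the divergence of a field which, with
  two derivatives, is bounded by $C(1+\abs z)^C(1+\abs x)\varphi(x)$.
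  Integrate with respect to $\nu$ and apply Lemma \ref{lem:lln}. The
  result, applied to $a^2$, and Cauchy--Schwarz show that $a^\nu$ is
  controlled.

  (\ref{rule:ftc}) We have $x\varphi=\nabla k$, where $k$ is a multiple
  of $(1+\abs x^2)^{-m-1}$. This kernel is admissible in Lemma
  \ref{lem:lln}, and
  \begin{equation*}
    -t\partial_t(\varphi_{(t)}*u_t)=\varphi_{(t)}*(-t\partial_tu)
    +\frac12\sum_i(\partial_ik)_{(t)}*(\sqrt t\,\partial_iu).
  \end{equation*}
  Since $\varphi_{(t)}*u_t-u_t$ is bounded, we get
  $u(x,\tau)\simeq\av{-t\partial_tu}$. Finally
  $\av{t\Delta u}\simeq0$ by (\ref{rule:div}).
\end{proof}

\section{The local norm of a metric}
\label{sec:norm}

In this section and the next, $d$ is a continuous metric on $\R^m$,
$m\geq2$, such that
\begin{equation}
  \label{eq:weak}
  d(x,y)\leq Hd(x,z)\quad\text{whenever }
  \abs{x-y}\leq\abs{x-z}\leq r_0.
\end{equation}
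Here $1\leq H\leq2$. By dilating $\R^m$ we can make $r_0$ as large as we
wish. Let $\ell(x,r):=\sup_{\abs{y-x}\leq r}d(x,y)$. For $r\leq r_0$ we
have
\begin{align}
  \label{eq:l1}
  &d(x,y)\leq\ell(x,r)\leq Hd(x,y)&&\text{if }\abs{x-y}=r,\\
  \label{eq:l2}
  &\ell(y,r)\leq H^{2+\abs{x-y}/r}\ell(x,r)&&\text{for all }x,y,\\
  \label{eq:l3}
  &d(x,y)\leq Ce^{\abs{x-y}/r}\ell(x,r)&&\text{for all }x,y.
\end{align}
The last two estimates follow from the first by joining $x$ to $y$ with
steps of length $r$.

For $v\in\R^m$ define
\begin{equation*}
  h^0(x,t,v):=\sup\{\partial_vP_tu(x):u\text{ is $1$-Lipschitz for }d\}.
\end{equation*}
This is a norm in $v$. By the Kantorovich--Rubinstein theorem
\cite[Theorem 1.14]{Vil}, it equals the least $d$-cost of transporting
the positive part of $\partial_vp_t(x-\cdot)$ to the negative part. The
\defn{local norm} is the smoothed version
\begin{equation*}
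  h(\cdot,t,v):=P_{t/2}\,h^0(\cdot,t/2,v).
\end{equation*}
Its \defn{mean} $g$, its \defn{shape} $N$, and the \defn{gain} $G$ are
\begin{equation*}
  g:=\int h\,dv,\qquad
  N:=\int\Bigl(\frac hg-1\Bigr)v\otimes v\,dv,\qquad
  G:=\frac{t\Box g}g.
\end{equation*}
Note that $\tr N=0$. We also put $g^0:=\int h^0\,dv$ and $\psi:=\log g$.
Then
\begin{equation}
  \label{eq:psi}
  t\Box\psi=G-t\abs{\nabla\psi}^2.
\end{equation}

\begin{lemma}
  \label{lem:norm}
  Let $\eta>0$ and $R\geq1$. If $H$ is close enough to $1$ and $r_0$ is
  large enough, then the following holds for $t\leq R$ and $\abs v=1$.
  \begin{enumerate}
  \item \label{norm:size}
    $g(x,t)\asymp\ell(x,\sqrt t)/\sqrt t$.
  \item \label{norm:small}
    $\abs{h/g-1}$, $\sqrt t\abs{\nabla\psi}$, $t\abs{\nabla^2\psi}$,
    $\sqrt t\abs{\nabla N}$, and $t\abs{\nabla^2N}$ are at most $\eta$.
  \item \label{norm:sub}
    $h^0\leq h$, and $h_s\leq P_{s-t}h_t$ for $s\geq t$. The function
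    $h$ is locally Lipschitz in $t$, with $t\abs{\partial_th}\leq Cg$
    and $\Box h\geq0$. In particular $0\leq G\leq C$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Normalize so that $x=0$, $t=1$, and $\ell(0,1)=1$. Then $h^0\leq C$ by
  \eqref{eq:l3}. The two parts of $\partial_vp_1$ lie on opposite sides
  of the hyperplane $v^\perp$. So every transport plan gives mass at
  least $c>0$ to the pairs with $\abs y,\abs{y'}\leq C$ and
  $\abs{y-y'}\geq1$. Thus $h^0\geq c$ by \eqref{eq:l1} and
  \eqref{eq:l2}.

  Let $\iota$ be an isometry of $\R^m$ with $\abs{\iota(0)}\leq1$. Take
  an optimal plan for $h^0(0,1,v)$, and estimate the cost of its image
  under $\iota$. Fix a small $\theta>0$ and assume $r_0\geq2/\theta$. If
  $\abs y,\abs{y'}\leq1/\theta$ and $\abs{y-y'}\geq\theta$, then
  \eqref{eq:l1} and \eqref{eq:l2} give
  $d(\iota y,\iota y')\leq H^{C/\theta^2}d(y,y')$. If
  $\abs{y-y'}<\theta$, then $y$ is within distance $\theta$ of
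  $v^\perp$. By \eqref{eq:l3} and Gaussian decay, these pairs and the
  pairs that leave the ball of radius $1/\theta$ contribute at most
  $C\theta$. So the cost is at most
  $H^{C/\theta^2}h^0(0,1,v)+C\theta$.

  Choose first $\theta$, and then $H$ and $r_0$. For any given $\eta'>0$
  we obtain
  \begin{equation*}
    \abs{\log h^0(y,t,v')-\log h^0(x,t,v)}\leq
    \eta'\bigl(1+\abs{x-y}/\sqrt t\bigr)
  \end{equation*}
  for unit vectors $v,v'$. Integration against the heat kernel and its
  derivatives yields (\ref{norm:size}) and (\ref{norm:small}).

  The identity $\partial_vP_su=P_{s-t}\partial_vP_tu$ implies
  $h^0_s\leq P_{s-t}h^0_t$. This gives the first two claims of
  (\ref{norm:sub}), and hence $\Box h\geq0$. By \eqref{eq:l3},
  $t\abs{\partial_t\partial_vP_tu}\leq Cg$ uniformly in $u$. This gives
  the bound for $\partial_th$.
\end{proof}

\section{The gain exceeds the loss}
\label{sec:gain}

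Choose $L=L(m)$ so large that, with $\Lambda:=\log\frac{L+1}2$ and
$R:=2L+2$,
\begin{equation}
  \label{eq:L}
  \tfrac74\Lambda-108m\geq\tfrac32\log R.
\end{equation}
Assume the conclusions of Lemma \ref{lem:norm}, with an $\eta$ that will
be chosen at the end of this section. Constants $C$ depend only on $m$.
The activity is $E:=G+t\abs{\nabla\psi}^2+t\abs{\nabla N}^2$. Thus
$\AC=\GC+\VC+\NC$, where
\begin{equation*}
  \GC:=\av G,\qquad\VC:=\av{t\abs{\nabla\psi}^2},\qquad
  \NC:=\av{t\abs{\nabla N}^2}.
\end{equation*}
By \eqref{eq:psi} and Lemma \ref{lem:rules} (\ref{rule:ftc}),
\begin{equation}
  \label{eq:growth}
  \psi(x,\tau)\simeq\GC-\VC.
\end{equation}
We have to compare the two terms. First, the shape hardly fluctuates,
because it has no room to do so.

\begin{lemma}
  \label{lem:shape}
  $\NC\preceq C\eta\AC$.
\end{lemma}

\begin{proof}
  Since $\Box h\geq0$ for each $v$, we have
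  $\abs{\Box(gN)}\leq C\Box g$. Therefore
  $t\abs{\Box N}\leq CG+2t\abs{\nabla\psi}\abs{\nabla N}\leq CE$. As
  $\abs N\leq\eta$, it follows that
  $t\Box\abs N^2\geq2t\abs{\nabla N}^2-C\eta E$. Apply Lemma
  \ref{lem:rules} (\ref{rule:ftc}) to the bounded function $\abs N^2$.
\end{proof}

The flow will be diverted by means of the vector field
\begin{equation*}
  Y(\cdot,t):=4\int_t^{Lt}\nabla\psi_s\,ds.
\end{equation*}
Note that $DY$ is symmetric, $\abs{DY}+\abs Y/\sqrt t\leq C\eta$, and
$Y/\sqrt t$ is controlled.

\begin{lemma}
  \label{lem:Y}
  The field $Y$ satisfies
  \begin{align*}
    \av{Y\cdot\nabla\psi}&\succeq8\Lambda\VC-C\eta\AC,\\
    \av{\abs Y^2/t}&\preceq48L\VC+C\eta\AC,\\
    \av{\abs{DY}^2}\simeq\av{(\dv Y)^2}&\preceq32\Lambda\VC+C\eta\AC.
  \end{align*}
\end{lemma}

\begin{proof}
  Let $s,s'\in[t,Lt]$ and $c=(s+s')/2$. Write
  $\psi^\pm=\psi_{c\pm\sigma}$, and use a dot for the time derivative of
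  $\psi$. Since $\dot\psi=\Delta\psi-\Box\psi$,
  \begin{equation*}
    \frac{\partial}{\partial\sigma}(\nabla\psi^-\cdot\nabla\psi^+)
    =\dv(\dot\psi^+\nabla\psi^--\dot\psi^-\nabla\psi^+)
    +\Box\psi^+\Delta\psi^--\Box\psi^-\Delta\psi^+.
  \end{equation*}
  Recall that $t\abs{\Delta\psi}\leq C\eta$ and $t\abs{\Box\psi}\leq E$.
  Integrate in $\sigma$ from $0$ to $\abs{s-s'}/2$. We see that
  $t\nabla\psi_s\cdot\nabla\psi_{s'}$ and $t\abs{\nabla\psi_c}^2$ differ
  by a term $\sqrt t\dv X$ with $X$ controlled, and by an error of at
  most $C\eta\int_t^{Lt}E_\sigma\,d\sigma/\sigma$. Let $\beta$ be a
  finite positive measure on $[1,L]^2$. Integrating with respect to
  $\beta$ and using Lemma \ref{lem:rules} (\ref{rule:div}),
  (\ref{rule:move}), we obtain
  \begin{equation}
    \label{eq:cov}
    \left|\Bigl\langle\int t\nabla\psi_{at}\cdot\nabla\psi_{a't}\,
      d\beta(a,a')\Bigr\rangle-\VC\int\frac{2\,d\beta}{a+a'}\right|
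    \preceq C\eta\|\beta\|\AC.
  \end{equation}
  The first two claims follow, because
  $\int_1^L\frac{2\,da}{1+a}=2\Lambda$ and
  $\int_1^L\!\int_1^L\frac{2\,da\,da'}{a+a'}\leq4L\log2\leq3L$.

  For the third, note that
  $\abs{DY}^2-(\dv Y)^2=\dv(DY\,Y-Y\dv Y)$. Moreover
  $\dv Y=4(\psi_{Lt}-\psi_t)+4\int_t^{Lt}\Box\psi_s\,ds$, and so
  \begin{equation*}
    (\dv Y)^2=4\dv\bigl((\psi_{Lt}-\psi_t)Y\bigr)
    +4Y\cdot(\nabla\psi_t-\nabla\psi_{Lt})
    +4\dv Y\int_t^{Lt}\Box\psi_s\,ds.
  \end{equation*}
  The function $\psi_{Lt}-\psi_t$ is bounded, so the first term is
  negligible. The last term contributes at most $C\eta\AC$. Apply
  \eqref{eq:cov} to the middle term.
\end{proof}

In particular $DY$ is controlled. For an $m\times m$ matrix $M$ let
\begin{equation*}
  q(M):=\int\bigl(\abs{Mv}^2-(v\cdot Mv)^2\bigr)\,dv.
\end{equation*}
This quadratic form is nonnegative, and is unchanged when a multiple of
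the identity $I$ is added to $M$. For symmetric $M$ it equals
$\frac{\abs M^2}{m+2}-\frac{(\tr M)^2}{m(m+2)}$. Hence
\begin{equation}
  \label{eq:q}
  \av{q(DY)}\preceq\frac{m-1}m\cdot\frac{32}{m+2}\Lambda\VC+C\eta\AC.
\end{equation}

\begin{lemma}
  \label{lem:taylor}
  At each point $(y,t)$ and for every matrix $M$,
  \begin{equation*}
    \frac1g\int h(v+Mv)\,dv\leq1+\frac{\tr M}m+(m+1)N:M+\frac{q(M)}2
    +C\eta\abs M^2+C\abs M^3.
  \end{equation*}
\end{lemma}

\begin{proof}
  For $\abs M\geq1/2$ the last term dominates. Let $\abs M<1/2$ and
  write $h(v)/g=\abs v+h^1(v)$. Taylor's formula gives
  $\int\abs{v+Mv}\,dv=1+\tr M/m+q(M)/2+O(\abs M^3)$. Since $h^1$ is
  homogeneous of degree $1$, a change of variables in the unit ball
  gives
  \begin{equation*}
    \int h^1(v+Mv)\,dv=\int
    \frac{h^1(v)\,dv}{\det(I+M)\,\abs{(I+M)^{-1}v}^{m+1}}.
  \end{equation*}
  The weight on the right is $1-\tr M+(m+1)v\cdot Mv+O(\abs M^2)$.
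  Finally, $h^1$ has mean zero and $\abs{h^1}\leq\eta$ on the sphere.
\end{proof}

\begin{lemma}
  \label{lem:gain}
  $\frac32\VC\preceq\GC+C\sqrt\eta\,\AC$.
\end{lemma}

\begin{proof}
  We estimate $\delta:=(P_{Rt-t}g_t-g_{Rt})/g_t$ from both sides.

  \smallskip
  (1) By Duhamel's formula,
  $g_t\delta=\int_t^{Rt}P_{Rt-s}(g_sG_s)\,ds/s$. For $t\leq s\leq Rt$,
  Lemma \ref{lem:norm} gives
  \begin{equation*}
    g_s(y)\leq P_{s-t}g_t(y)\leq(1+C\eta)\,
    e^{\eta\abs{x-y}/\sqrt t}g_t(x).
  \end{equation*}
  Thus, by Lemma \ref{lem:rules} (\ref{rule:move}),
  \begin{equation}
    \label{eq:upper}
    \av\delta\preceq(1+C\eta)\,\GC\log R.
  \end{equation}

  \smallskip
  (2) Let $T=(L+1)t$, so that $Rt=2T$. Fix $z\in\R^m$. Put
  $p(y)=p_{Lt}(z-y)$ and $\zeta=\nabla\log p=(z-y)/(2Lt)$. Define a
  matrix field $M$ by
  \begin{equation*}
    pM:=\dv(pY)I-D(pY),\quad\text{i.e.,}\quad
    M=(\dv Y+Y\cdot\zeta)I-DY-Y\otimes\zeta.
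  \end{equation*}
  For each constant vector $v$ the field
  $pMv=v\dv(pY)-\partial_v(pY)$ is divergence free. So for every $u$
  that is $1$-Lipschitz for $d$,
  \begin{equation*}
    \partial_vP_Tu(z)=\int p\,(v+Mv)\cdot\nabla P_tu\,dy
    \leq\int p\,h(y,t,v+Mv)\,dy.
  \end{equation*}
  Take the supremum over $u$, average over $v$, and use Lemma
  \ref{lem:taylor}. The terms that are linear in $M$ are integrated by
  parts:
  \begin{gather*}
    \int pg\,\frac{\tr M}m\,dy
    =-\frac{m-1}m\int pg\,Y\cdot\nabla\psi\,dy,\\
    \int pg\,N:M\,dy=\int p\,Y\cdot\dv(gN)\,dy.
  \end{gather*}
  In the second identity we used $\tr N=0$. Furthermore
  $q(M)\leq\frac98q(DY)+9\abs Y^2\abs\zeta^2$. Altogether
  \begin{equation*}
    P_{Lt}g_t(z)-g^0_T(z)\geq\int p(y)g_t(y)\,\mathcal I(y,z)\,dy,
  \end{equation*}
  where
  \begin{multline*}
    \mathcal I:=\frac{m-1}mY\cdot\nabla\psi-\frac9{16}q(DY)
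    -\frac92\abs Y^2\abs\zeta^2-C\abs Y\abs{\nabla N}\\
    -C\eta\Bigl(1+\frac{\abs{z-y}}{\sqrt t}\Bigr)^3
    \Bigl(\abs{DY}^2+\frac{\abs Y^2}t+E\Bigr).
  \end{multline*}

  \smallskip
  (3) Apply $P_T$ to this inequality. Since $P_Tg^0_T=g_{Rt}$, we obtain
  \begin{equation*}
    \delta(x,t)\geq\iint p_T(x-z)\,p_{Lt}(z-y)\,
    \frac{g_t(y)}{g_t(x)}\,\mathcal I(y,z)\,dy\,dz.
  \end{equation*}
  The quotient of the $g$'s differs from $1$ by at most
  $\eta se^{\eta s}$, where $s=\abs{x-y}/\sqrt t$. By Lemma
  \ref{lem:rules} (\ref{rule:move}) and Lemma \ref{lem:Y}, replacing it
  by $1$ costs at most $C\eta\AC$ after $\av\cdot$ is taken. The same
  holds for the last term of $\mathcal I$. Next,
  \begin{equation*}
    \av{\abs Y\abs{\nabla N}}\leq\sqrt\eta\,\av{\abs Y^2/t}
    +\NC/\sqrt\eta\preceq C\sqrt\eta\,\AC
  \end{equation*}
  by Lemma \ref{lem:shape}. Finally,
  $\int p_{Lt}(z-y)\abs\zeta^2dz=m/(2Lt)$. So Lemma \ref{lem:rules}
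  (\ref{rule:move}), Lemma \ref{lem:Y}, and \eqref{eq:q} give
  \begin{equation*}
    \av\delta\succeq\Bigl[\frac{m-1}m\Bigl(8-\frac{18}{m+2}\Bigr)\Lambda
    -108m\Bigr]\VC-C\sqrt\eta\,\AC.
  \end{equation*}
  The coefficient of $\Lambda$ is at least $7/4$, because $m\geq2$. The
  claim follows from \eqref{eq:L} and \eqref{eq:upper}.
\end{proof}

By Lemmas \ref{lem:shape} and \ref{lem:gain},
$\AC\preceq\frac53\GC+C\sqrt\eta\,\AC$ and
$\GC-\VC\succeq\frac13\GC-C\sqrt\eta\,\AC$. We now fix $\eta=\eta(m)$ so
small that these imply $\GC-\VC\succeq\frac17\AC$. Then
\eqref{eq:growth} shows that for almost every $x$ and all
$\tau\in(0,1]$,
\begin{equation}
  \label{eq:final}
  \tfrac18\AC(x,\tau)-C_x\leq\psi(x,\tau)\leq2\AC(x,\tau)+C_x.
\end{equation}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:measure}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $H_0>1$ be a value of $H$ that is admissible in Lemma
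  \ref{lem:norm} for the $\eta$ and $R$ of the last section.

  If $f$ is defined on $S^m$, we compose it with the inverse
  stereographic projection $\Pi\colon\R^m\to S^m$. This does not
  increase the distortion. Indeed, $\abs{x-y}\leq\abs{x-z}\leq r$ implies
  $\abs{\Pi x-\Pi y}\leq(1+Cr)\abs{\Pi x-\Pi z}$. So $\Pi y$ is within
  distance $Cr\abs{\Pi x-\Pi z}$ of the ball around $\Pi x$ with radius
  $\abs{\Pi x-\Pi z}$. By quasisymmetry, the resulting error in the
  target is $o(1)\abs{f(\Pi x)-f(\Pi z)}$, uniformly as $r\to0$.

  Thus we may assume that $d(x,y):=\abs{f(x)-f(y)}$ is a metric on
  $\R^m$ satisfying \eqref{eq:weak}, with $H=H_0$ and $r_0$ large. By
  \eqref{eq:l1} and Lemma \ref{lem:norm} (\ref{norm:size}),
  \begin{equation}
    \label{eq:quotient}
    \log\frac{d(x,y)}{\abs{x-y}}=\psi(x,\abs{x-y}^2)+O(1).
  \end{equation}
  As $\tau$ decreases to $0$, the quantity $\AC(x,\tau)$ increases. So it
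  is either bounded or tends to infinity. The theorem follows from
  \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
  The set where the first alternative holds is a countable union of sets
  on which $f$ is bi-Lipschitz. This gives the claim on $\mu_r$, and
  $\mu_r\ll\HC^m$.

  Let $\HC^m(Z)<\infty$ and $j\geq1$. The set where the second
  alternative holds is contained in the increasing union, over
  $i\geq1$, of the closed sets
  \begin{equation*}
    X_i=\{x:d(x,y)\geq j\abs{x-y}\text{ whenever }\abs{x-y}<1/i\}.
  \end{equation*}
  On $f(X_i)$ the map $f^{-1}$ is locally $1/j$-Lipschitz. Thus the
  Lebesgue measure of $X_i\cap f^{-1}(Z)$ is at most $Cj^{-m}\HC^m(Z)$.
  Letting $i\to\infty$ and then $j\to\infty$ gives $\mu_s(Z)=0$.

  Assume now that no weak tangent of $\SC$ is bi-Lipschitz equivalent to
  $\R^m$. We claim that there is $j\geq2$ with
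  \begin{equation}
    \label{eq:active}
    \int_{t/j}^{jt}(\varphi_{(s)}*E_s)(x)\,\frac{ds}s\geq\frac1j
    \quad\text{for all }x\in\R^m,\ t\leq1/j.
  \end{equation}
  Otherwise choose for each $j$ a pair $(x_j,t_j)$ at which this fails.
  The functions
  \begin{equation*}
    \psi^j(y,s):=\psi(x_j+\sqrt{t_j}\,y,t_js)-\psi(x_j,t_j)
  \end{equation*}
  are eventually uniformly Lipschitz on each compact subset of
  $\R^m\times(0,\infty)$. Both $\nabla\psi^j$ and $\Box\psi^j$ tend to
  $0$ in $L^1_{\mathrm{loc}}$. Hence $\psi^j\to0$ locally uniformly. By
  \eqref{eq:quotient}, a subsequence of the metrics
  $d(x_j+\sqrt{t_j}\,y,x_j+\sqrt{t_j}\,y')/\ell(x_j,\sqrt{t_j})$
  converges locally uniformly to a metric comparable to $\abs{y-y'}$.
  Since $f$ is quasisymmetric, the limit is a weak tangent of $\SC$.
  This is a contradiction.

  By \eqref{eq:active}, $\AC(x,\tau)\geq c\log(1/\tau)-C$ for some
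  $c>0$. So \eqref{eq:final} and \eqref{eq:quotient} yield an
  $a\in(0,1)$ such that $d(x,y)\geq\abs{x-y}^{1-a}$ for almost every $x$
  and all $y$ close to $x$. Therefore $\dim_*\mu\geq m/(1-a)>m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gehring}]
  Normalized $K$-quasiconformal maps of $\R^n$ form a compact family,
  and the $1$-quasiconformal ones are similarities. So as $K\to1$, we
  have $H(F)\to1$, and the image of the unit ball is
  $\delta$-Reifenberg flat with $\delta\to0$. Theorem \ref{thm:measure}
  gives the first claim. Lewis, Nystr\"om, and Vogel \cite{LNV} proved
  that for $p\geq n$ and $\delta<\delta(p,n)$, the $p$-harmonic measure
  of a $\delta$-Reifenberg flat domain in $\R^n$ is concentrated on a
  set of $\sigma$-finite $\HC^{n-1}$-measure. Such a set is a null set
  of $\mu_s$.
\end{proof}

\section{Almost affine maps}
\label{sec:affine}

Let $f\colon\R^2\to\R^n$ be $(\epsilon,K)$-affine with $\epsilon$ small.
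Constants may depend on $n$ and on an upper bound for $K$. Write
$A^{x,r}$ for the linear map in \eqref{eq:affine}. It changes by at most
$C\epsilon\abs{A^{x,r}}$ if $r$ is halved, or if $x$ is moved by at most
$r$. By chaining, the left side of \eqref{eq:affine} is at most
$C\epsilon r\abs{A^{x,r}}e^{\abs{x-y}/r}$ for all $y$. Now put
$A(x,t):=DP_tf(x)$. Integration against the heat kernel shows that for
$\sqrt t\leq r_0/4$,
\begin{equation}
  \label{eq:A}
  \frac{\abs{P_tf-f}}{\sqrt t}+\abs{A-A^{x,\sqrt t}}
  +\sqrt t\abs{\nabla A}+t\abs{\nabla^2A}\leq C\epsilon\abs A.
\end{equation}
In particular $\kappa(A)\leq K+C\epsilon$, and
\begin{equation}
  \label{eq:Aquot}
  \abs{f(x)-f(y)}\asymp\abs{x-y}\,\abs{A(x,\abs{x-y}^2)}.
\end{equation}

On injective $n\times2$ matrices consider the functions
\begin{equation*}
  \WC:=\kappa+2\log\sigma_2,\qquad
  \KC:=\frac12\Bigl(\kappa+\frac1\kappa\Bigr)=\frac{\abs A^2}{2J}.
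\end{equation*}
Given $A$, choose orthonormal bases in which $A$ is diagonal with
entries $\sigma_1,\sigma_2$. For a matrix $B$ let $B^\top=(b_{ij})$
consist of its first two rows, and let $B^\perp$ consist of the others.

\begin{lemma}
  \label{lem:hessian}
  The function $\KC$ is smooth, and $\WC$ is locally of class
  $C^{2,1}$. Their second derivatives at $A$ in the direction $B$ are
  \begin{align*}
    \WC''&=\frac{2}{\sigma_2^2}\Bigl((\kappa-1)b_{22}^2
      +\frac{(b_{12}-b_{21})^2}{\kappa+1}-\det B^\top\Bigr)
      +\frac{\abs{B^\perp e_1}^2+\kappa(2-\kappa)\abs{B^\perp e_2}^2}J,\\
    \KC''&=\frac{\abs{B^\top-\tr(A^{-1}B^\top)A}^2}J
      -\frac{\abs A^2}{J^2}\det B^\top
      +\frac{\kappa^2-1}{2J}\Bigl(\frac{\abs{B^\perp e_1}^2}{\kappa^2}
      -\abs{B^\perp e_2}^2\Bigr).
  \end{align*}
  In the first term of $\KC''$ we regard $A$ as a $2\times2$ matrix.
\end{lemma}

\begin{proof}
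  With $u=\log\kappa$ we have $\WC=\log J+\KC+(\sinh u-u)$. Here
  $\sinh u$ is a constant multiple of the norm of the traceless part of
  $A^TA/J$. Also $\sinh u-u$ is the product of $\sinh^3u$ and a smooth
  function of $\sinh^2u$. This gives the regularity. By continuity we
  may now assume $\kappa>1$.

  Let $w(\sigma_1,\sigma_2)$ be a function of the singular values, with
  partial derivatives $w_i$, $w_{ij}$. Adding $sB^\perp$ increases $A^TA$
  by $s^2(B^\perp)^TB^\perp$. For a $2\times2$ matrix $(a_{ij})$ of
  positive determinant,
  $(\sigma_1\pm\sigma_2)^2=(a_{11}\pm a_{22})^2+(a_{12}\mp a_{21})^2$.
  Hence the second derivative of $w$ in the direction $B$ is
  \begin{multline*}
    \sum_{i,j}w_{ij}b_{ii}b_{jj}
    +\frac{w_1+w_2}{\sigma_1+\sigma_2}\frac{(b_{12}-b_{21})^2}2
    +\frac{w_1-w_2}{\sigma_1-\sigma_2}\frac{(b_{12}+b_{21})^2}2\\
    +\sum_i\frac{w_i}{\sigma_i}\abs{B^\perp e_i}^2.
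  \end{multline*}
  For $\WC$, at $(\kappa,1)$, we have $w_1=1$, $w_2=2-\kappa$,
  $w_{11}=0$, $w_{12}=-1$, and $w_{22}=2\kappa-2$. This gives the first
  formula. The normal terms of $\KC''$ are found in the same way. Its
  tangential terms are obtained by differentiating
  $\abs A^2/(2\det A)$.
\end{proof}

We now assume $K\leq2$ and use Section \ref{sec:sums} with
$R=1/\epsilon$. After a dilation, \eqref{eq:A} holds for $t\leq R$. The
activity is $E:=t\abs{\nabla A}^2/J$. Then $\AC=\TC+\BC$, where
\begin{equation*}
  \TC:=\Bigl\langle\frac tJ\sum_i\abs{(\partial_iA)^\top}^2\Bigr\rangle,
  \qquad
  \BC:=\Bigl\langle\frac tJ\sum_i\abs{(\partial_iA)^\perp}^2\Bigr\rangle.
\end{equation*}
Up to a bounded error, $\BC$ is the total bending $\BC(x,\sqrt\tau)$ of
the introduction. The determinants in Lemma \ref{lem:hessian} turn out
to be negligible.

\begin{lemma}
  \label{lem:null}
  Let $c(A)$ be $2/\sigma_2^2$ or $\abs A^2/J^2$. Then for $i=1,2$,
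  \begin{equation*}
    \abs{\av{t\,c(A)\det(\partial_iA)^\top}}\preceq C\sqrt\epsilon\,\AC.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $w=\partial_iP_tf$ and $\bar w=\partial_iP_{Rt}f$. Since
  $Dw=\partial_iA$, we have
  \begin{equation*}
    c(A)\det(\partial_iA)^\top
    =\omega(A)\cdot(\partial_1w\wedge\partial_2w),\qquad
    \omega(A):=\frac{c(A)}J\,Ae_1\wedge Ae_2.
  \end{equation*}
  The function $\omega$ is locally Lipschitz and homogeneous of degree
  $-2$. By \eqref{eq:A} and the heat equation,
  $\abs{w-\bar w}\leq C\epsilon\abs A\log R$ and
  $\abs{A(x,Rt)}\asymp\abs{A(x,t)}$. Write
  \begin{multline*}
    2\,\partial_1w\wedge\partial_2w
    =\partial_1\bigl((w-\bar w)\wedge\partial_2w\bigr)
    -\partial_2\bigl((w-\bar w)\wedge\partial_1w\bigr)\\
    +\partial_1\bar w\wedge\partial_2w-\partial_2\bar w\wedge\partial_1w,
  \end{multline*}
  and multiply by $t\omega(A)$. The first line gives a term
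  $\sqrt t\dv X$ with $X$ controlled, and terms containing
  $\nabla(\omega(A))$ that are at most $C\epsilon E\log R$. The second
  line is at most $CR^{-1/2}(E(x,t)+E(x,Rt))$. Apply Lemma
  \ref{lem:rules}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
  Since $\Box A=0$, we have
  $\Box\Phi(A)=\sum_i\Phi''(\partial_iA,\partial_iA)$ for every $C^2$
  function $\Phi$. We apply Lemma \ref{lem:rules} (\ref{rule:ftc}) and
  the last two lemmas, first to $\KC(A)$ and then to $\WC(A)$.

  The function $\KC(A)$ is bounded. The linear map
  $B\mapsto B-\tr(A^{-1}B)A$ on $2\times2$ matrices is an involution of
  bounded norm, so it is bounded below. Hence, with some $c>0$,
  \begin{equation*}
    0\simeq\av{t\Box\KC(A)}\succeq
    c\TC-C(K-1+\epsilon)\BC-C\sqrt\epsilon\,\AC.
  \end{equation*}
  For small $\epsilon$ this gives
  $\TC\preceq C(K-1+\sqrt\epsilon)\BC$, and so $\AC\preceq C\BC$.

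  Next, $\WC(A)=2\log\abs A+O(1)$, and
  $K(2-K)-C\epsilon\leq\kappa(2-\kappa)\leq1$. Therefore
  \begin{equation*}
    K(2-K)\BC-C\sqrt\epsilon\,\AC\preceq2\log\abs{A(x,\tau)}
    \preceq\BC+C\TC+C\sqrt\epsilon\,\AC.
  \end{equation*}
  The error $C_x(1+\AC^{2/3})$ is at most $\sqrt\epsilon\,\BC+C_x'$.
  Together with \eqref{eq:Aquot} this proves the estimate. If $c_1>0$,
  then the alternative of Theorem \ref{thm:main} holds for $f$, and
  $\mu\ll\HC^2$ follows as in Section \ref{sec:proofs}.
\end{proof}

\section{Compression with distortion larger than two}
\label{sec:example}

We construct the map of Theorem \ref{thm:example} by adding oscillations
of small slope at geometrically decreasing scales. Normal oscillations
are the corrugations of Nash and Kuiper \cite{Nas}, \cite{Kui}.
Tangential ones are laminations, as in \cite{MS}. Fix numbers
$2<K_1<K_2<K_3<K$. Constants may depend on these numbers, but not on
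the small parameter $\epsilon$. It is enough to prove the theorem with
$K+C\epsilon$ and $C\epsilon$ in place of $K$ and $\epsilon$.

\subsection{The moves}

For injective $3\times2$ matrices let
$U:=\exp(s(\WC-\gamma\KC))$, where $\gamma,s>0$. This function is
homogeneous of degree $2s$, so $U\asymp\abs A^{2s}$ where
$\kappa\leq K$. Choose first $\gamma$ and then $s$ so small that the
following two statements hold.
\begin{enumerate}
\item[(a)] Let $K_1\leq\kappa(A)\leq K$, and let $\xi$ be the singular
  direction of $\sigma_2$. Then $U$ and $\kappa$, as functions of $A^TA$,
  have negative derivative in the direction $\xi\otimes\xi$.
\item[(b)] Let $\kappa(A)\leq K_1$, and let $\xi$ be a singular
  direction of $\sigma_1$. Then $U''(B,B)<0$ for $B=A\xi\otimes\xi$.
\end{enumerate}
For (a), note that
$\sigma_2\,\partial_{\sigma_2}(\WC-\gamma\KC)
=2-\kappa+\frac\gamma2(\kappa-\frac1\kappa)$ and $K_1>2$. For (b), note
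that $\WC''(B,B)=0$ and $\KC''(B,B)>0$ by Lemma \ref{lem:hessian}.

The inequalities in (a) and (b) are open conditions on $(A,\xi)$. They
are invariant under scaling $A$ and $\xi$. By compactness there are
vectors $\xi_1,\dots,\xi_p\in2\pi\Z^2\setminus\{0\}$ and smooth functions
$\alpha_i(A)\geq0$, homogeneous of degree $0$, with the following
properties. We have $\sum\alpha_i^2\geq1$ where $\kappa\leq K$. Each
index $i$ is a \defn{wrinkle} or a \defn{stretch}. For a wrinkle, the
inequalities of (a) hold with $\xi_i$ on the support of $\alpha_i$. For
a stretch, the inequality of (b) and $\kappa<K_2$ hold there.

Let $\mathbf n(A)$ be the oriented unit normal of the image of $A$. For
a stretch and a wrinkle, respectively, put
\begin{align*}
  \Gamma_i(A,\theta)&:=\epsilon\alpha_i\sin\theta\,A\xi_i,\\
  \Gamma_i(A,\theta)&:=\epsilon\alpha_i\abs A\sin\theta\,\mathbf n
  -\tfrac18\epsilon^2\alpha_i^2\abs A^2\sin2\theta\,A(A^TA)^{-1}\xi_i.
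\end{align*}
Let $A^{i,\theta}:=A+\partial_\theta\Gamma_i(A,\theta)\otimes\xi_i$. For
a wrinkle, the identity $\cos^2\theta-\frac12\cos2\theta=\frac12$ gives
\begin{equation*}
  (A^{i,\theta})^TA^{i,\theta}=A^TA
  +\tfrac12\epsilon^2\alpha_i^2\abs A^2\xi_i\otimes\xi_i
  +O(\epsilon^4\abs A^2).
\end{equation*}
So by Taylor's formula there is $c>0$ such that, for $\kappa(A)\leq K$,
\begin{align}
  \label{eq:Udrop}
  \frac1{2\pi}\int_0^{2\pi}U(A^{i,\theta})\,d\theta
  &\leq(1-c\epsilon^2\alpha_i^2+C\epsilon^3)U(A)
  &&\text{for all }i,\\
  \label{eq:kdrop}
  \kappa(A^{i,\theta})
  &\leq\kappa(A)-c\epsilon^2\alpha_i^2+C\epsilon^3
  &&\text{for wrinkles and all }\theta.
\end{align}

\subsection{The embedding of the plane}

Fix an integer $L\geq\epsilon^{-3}$ and let $r_j=L^{-j}$. Start with
$f_0(x)=(x,0)$. Given $f_j$, let $A_j=Df_j$. Let $\bar A_j$ be its
convolution with a standard mollifier at the scale $r_{j+1}$. Put
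\begin{equation*}
  f_{j+1}(x):=f_j(x)+r_{j+1}\Gamma_i(\bar A_j(x),\theta),
  \qquad\theta=\xi_i\cdot x/r_{j+1},
\end{equation*}
where $i\equiv j+1\pmod p$. The $p$ consecutive steps with
$i=1,\dots,p$ form a \defn{cycle}. Each $A_j$ is $\Z^2$-periodic.

\begin{lemma}
  \label{lem:steps}
  If $\epsilon$ is small, then for all $j$,
  \begin{equation*}
    \kappa(A_j)\leq K,\qquad
    r_j\abs{\nabla A_j}\leq C\epsilon\abs{A_j},\qquad
    \abs{A_{j+1}-A_j^{i,\theta}}\leq C\epsilon^3\abs{A_j}.
  \end{equation*}
  Moreover $\int_{[0,1]^2}\abs{A_j}^{2s}\leq Ce^{-c'j}$ for some
  $c'=c'(\epsilon)>0$.
\end{lemma}

\begin{proof}
  Assume that $\kappa(A_j)\leq K$ and
  $r_j\abs{\nabla A_j}\leq\abs{A_j}$. Then
  \begin{equation*}
    \abs{\bar A_j-A_j}+r_{j+1}\abs{\nabla\bar A_j}
    +r_{j+1}^2\abs{\nabla^2\bar A_j}\leq C\abs{A_j}/L.
  \end{equation*}
  Differentiating the definition of $f_{j+1}$ gives the third estimate,
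  and
  $r_{j+1}\abs{\nabla A_{j+1}}\leq(1/L+C\epsilon)\abs{A_j}$. This
  implies the second estimate for $j+1$.

  During a cycle, $A_j(x)$ changes by a relative amount $O(\epsilon)$.
  So $\kappa$ changes by at most $C_1\epsilon$. We claim that
  $\kappa\leq K_3+C_1\epsilon$ at the start of every cycle. If a cycle
  starts with $\kappa\leq K_3$, then it ends with
  $\kappa\leq K_3+C_1\epsilon$. If it starts with
  $K_3<\kappa\leq K_3+C_1\epsilon$, then $\kappa>K_2$ throughout, and
  the functions $\alpha_i$ of all stretches vanish. By \eqref{eq:kdrop}
  and $\sum\alpha_i^2\geq1$, the value of $\kappa$ drops by at least
  $c\epsilon^2-C\epsilon^3>0$ during this cycle. The claim follows. So
  always $\kappa\leq K_3+2C_1\epsilon<K$, which closes the induction.

  Divide $[0,1]^2$ into squares of side $r_{j+1}$. On each of them $A_j$
  is constant up to a relative error $C/L$, and $\theta$ is uniformly
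  distributed modulo $2\pi$. So \eqref{eq:Udrop} gives
  \begin{equation*}
    \int_{[0,1]^2}U(A_{j+1})\leq\int_{[0,1]^2}
    \bigl(1-c\epsilon^2\alpha_i(A_j)^2+C\epsilon^3\bigr)U(A_j).
  \end{equation*}
  Within a cycle, $\alpha_i(A_j)^2U(A_j)$ may be replaced by its value
  at the start of the cycle, at the expense of enlarging $C$. Thus each
  cycle multiplies the integral of $U$ by at most
  $1-c\epsilon^2+C\epsilon^3<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
  We have $\abs{f_{j+1}-f_j}\leq C\epsilon r_{j+1}\abs{A_j}$ and
  $\abs{A_{j+1}}\leq2\abs{A_j}$. So $f_j$ converges to a map $f$ with
  $\abs{f-f_j}\leq C\epsilon r_{j+1}\abs{A_j}$. By Lemma
  \ref{lem:steps}, $f$ satisfies \eqref{eq:affine} with $C\epsilon$ in
  place of $\epsilon$. One takes $A=A_j(x)$ for
  $r_{j+1}\leq r\leq r_j$, and $A=A_0$ for $r\geq1$. Thus $f$ is
  $(C\epsilon,K)$-affine at all scales.

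  By Lemma \ref{lem:steps} again,
  $\sum_je^{c'j/2}\abs{A_j(x)}^{2s}<\infty$ on a set $Z$ of full
  measure. So there is $a>0$ such that
  \begin{equation*}
    \abs{f(x)-f(y)}\leq C_x\abs{x-y}^{1+a}
    \quad\text{for }x\in Z,\ \abs{x-y}\leq1.
  \end{equation*}
  Hence $\dim_Hf(Z)\leq2/(1+a)<2$.

  It remains to extend $f$ to $\R^3$; compare \cite{TV} and \cite{ABT}.
  Let $A(x,t)=DP_tf(x)$ as before, so that \eqref{eq:A} holds for all
  $t>0$. For $(x,u)\in\R^2\times\R$ define $F(x,0):=f(x)$ and
  \begin{equation*}
    F(x,u):=P_{u^2}f(x)+u\sqrt{J(A)}\,\mathbf n(A),\qquad A=A(x,u^2).
  \end{equation*}
  Let $\widehat A$ be the $3\times3$ matrix obtained by adding to $A$
  the column $\sqrt{J(A)}\,\mathbf n(A)$. Its singular values are
  $\sigma_1\geq\sqrt{\sigma_1\sigma_2}\geq\sigma_2$.

  We claim that on every ball of radius $r$ in $\R^3$, the map $F$
  differs by at most $C\epsilon r\abs A$ from an affine map with linear
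  part $\widehat A$, where $A$ is a suitable value of the function
  $A(x,t)$. By \eqref{eq:A}, $DF=\widehat A+O(\epsilon\abs A)$ off the
  plane. This proves the claim for balls with center $(x,u)$ and radius
  at most $\abs u/2$. Any other ball lies in a ball of three times the
  radius that is centered on the plane. Consider such a ball, with
  center $(x_0,0)$ and radius $r$, and let $A=A(x_0,r^2)$. At its points
  $(x,u)$, the estimate \eqref{eq:A} gives
  \begin{equation*}
    \abs u\,\abs{A(x,u^2)-A}\leq C\epsilon\abs u
    \Bigl(\frac r{\abs u}\Bigr)^{C\epsilon}
    \log\Bigl(\frac{2r}{\abs u}\Bigr)\abs A\leq C\epsilon r\abs A,
  \end{equation*}
  and $\abs{P_{u^2}f(x)-f(x)}\leq C\epsilon r\abs A$. Together with
  \eqref{eq:affine} this proves the claim.

  Now let $x,y,z\in\R^3$ with $\abs{x-y}\leq\abs{x-z}=r>0$. By the
  claim,
  \begin{equation*}
    \abs{F(x)-F(y)}\leq(1+C\epsilon)\sigma_1r,\qquad
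    \abs{F(x)-F(z)}\geq(1-C\epsilon)\sigma_2r.
  \end{equation*}
  So $F$ is injective and continuous, and it satisfies the first
  assertion of the theorem with $K+C\epsilon$. Such a map is a
  quasiconformal homeomorphism of $\R^3$.
\end{proof}

\section{Open Problems}

Theorem \ref{thm:example} shows that $H_0\leq2$ when $m=2$.

\begin{problem}
  Does $H(f)<2$ imply $\mu\ll\HC^2$ for every quasisymmetric embedding
  $f\colon\R^2\to\R^n$, whether or not it is almost affine? What is the
  best constant for metric targets, and what is it for $m\geq3$?
\end{problem}

The bending in Theorem \ref{thm:affine} is measured on surfaces that are
defined by means of $f$.

\begin{problem}
  Can $\BC$ be replaced by a sum of squared $\beta$-numbers that depends
  on the set $f(\R^2)$ alone?
\end{problem}

Corollary \ref{cor:gehring} leaves out the classical harmonic measure.

\begin{problem}
  For a quasisphere in $\R^3$ of small distortion, is $\mu_s$ singular
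  to the harmonic measures of the two complementary domains?
\end{problem}

\end{document}
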